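\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Sk}{{\mathcal S}}
\newcommand{\Wk}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lmax}{\ell_{\max}}
\newcommand{\lmin}{\ell_{\min}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Non-Separable Tiling Hamiltonians]{Absolutely Continuous Density of States and Intervals in the Spectrum for Non-Separable Tiling Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study Schr\"odinger operators on $\R^d$ whose potential is carried by an incommensurable multiscale substitution tiling, such as a generalized pinwheel tiling. We prove that the density of states measure is absolutely continuous at all energies and all couplings, with no separability assumption. Under a Diophantine and a geometric condition on the substitution, we also prove that the spectrum is the closure of its interior and contains a half-line.
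\end{abstract}

\maketitle

\section{Introduction}

\subsection{Aperiodic Order and Spectral Theory}

Hierarchical tilings are the basic models of aperiodic solids. On the line, the Schr\"odinger operators associated with the classical examples have Cantor spectrum of zero Lebesgue measure, and hence a singular density of states measure \cite{Su,DFG14}. In higher dimensions two quite different features are expected, at least for weak coupling: the spectrum should fill intervals, and the density of states measure should be absolutely continuous.

Both features have been established for the square Fibonacci Hamiltonian. Damanik and Gorodetski \cite{DG} proved that its spectrum is an interval at small coupling. Damanik, Gorodetski and Solomyak \cite{DGS} proved that its density of states measure is absolutely continuous for almost all pairs of small coupling constants. This line of work has since advanced considerably. Separable continuum Fibonacci operators have a half-line in their spectrum \cite{DFG21}, and Algom, Rodriguez Hertz and Wang \cite{ARW} have shown that a convolution of self-conformal measures, one of them nonlinear, is absolutely continuous whenever the dimensions add up to more than one, with no exceptional parameters.

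All of this rests on separability, which turns the spectrum into a sum of Cantor sets and the density of states measure into a convolution. As is explained in \cite{DGS}, separable models serve as substitutes for genuinely higher-dimensional tilings, for which tools are lacking. For such tilings the general theory gives only logarithmic moduli of continuity for the integrated density of states \cite{CS,BK}, and for tight-binding models this function can even jump \cite{KLS,DEFM}. Half-lines in the spectrum, the Bethe--Sommerfeld property, are known for periodic potentials \cite{Pa} and for generic quasi-periodic trigonometric polynomials \cite{KPS}, by methods that depend on the Fourier expansion of the potential.

In this paper we establish both features for a class of hierarchical tilings that need not have any product structure. Cut a polytope into smaller similar copies of itself, inflate continuously, and cut each tile by the same rule when it reaches unit volume. If two of the contraction ratios are multiplicatively independent, the result is an \emph{incommensurable multiscale substitution tiling}. These tilings go back to Sadun's generalized pinwheel tilings \cite{Sa}, and were developed by Frank and Sadun \cite{FS} and by Smilansky and Solomon \cite{SS}. Place on each tile a rescaled copy of a bounded function, for instance the constant $\lambda$ on tiles of one kind and $0$ on the others. We prove the following about the resulting operator $-\Delta+V$.
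\begin{itemize}
\item Its density of states measure is absolutely continuous, at all energies and for every $\lambda$, with a density that is locally in every $L^p$, $p<\infty$ (Theorem~\ref{t.ac}). For the generalized pinwheel tilings this excludes only countably many angles.
\item Under two further conditions on the cutting rule, its spectrum is the closure of its interior and contains a half-line. For small $\lambda$ there are no gaps except possibly near the bottom of the spectrum (Theorem~\ref{t.int}).
\end{itemize}
To our knowledge, neither property was previously known for a non-separable hierarchical tiling in dimension $d\ge2$.

The scope of these results should be stated clearly. Our tilings have infinitely many tile sizes. The Fibonacci and Conway--Radin pinwheel tilings are resonant members of the families we consider, and they are excluded. For the pinwheel and Penrose tilings both questions remain open.

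\subsection{Dilations and Spectral Averaging}

The method of \cite{DGS} averages over a coupling constant, and so yields results for almost every operator in a family. Our starting point is that a single incommensurable tiling already contains an averaging parameter, namely the scale. Inflating a patch moves every eigenvalue down at a definite speed. The only other thing that happens is the subdivision of tiles, whose effect is controlled by spectral shift bounds. Since the density of states is the same at all inflation times, the averaged estimate is an estimate for the operator itself.

Averaging over a monotone parameter is Wegner's idea \cite{We}. Scaling was used for this purpose by Lenz, Peyerimhoff, Post and Veseli\'c \cite{LPPV} on metric graphs with random edge lengths. The closest deterministic precedent is due to Jitomirskaya and Kachkovskiy \cite{JK}, who obtain a Lipschitz integrated density of states for monotone quasi-periodic potentials by moving the phase and accounting for rank-one jumps. The inflation flow is the substitution semi-flow of \cite{SS}, and the spectral shift bound is that of Hundertmark, Killip, Nakamura, Stollmann and Veseli\'c \cite{HKNSV}.

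Averaging cannot rule out very small gaps, because eigenvalues might jump across a gap exactly when a tile is subdivided. To obtain intervals we fix the energy and build approximate eigenfunctions on larger and larger patches, correcting the energy at each step by a tiny inflation. There are two ways to enlarge the patch, and an arithmetic argument shows that subdivisions cannot obstruct both. Neither proof uses the dimension.

\subsection{Structure of the Paper}

Section~\ref{s.ac} sets up the operators and proves absolute continuity. Section~\ref{s.int} treats intervals in the spectrum. Section~\ref{s.ex} applies both theorems to pinwheel-type and cubic tilings, and Section~\ref{s.q} lists some open problems. An appendix shows that the density of states measure exists and that it and the spectrum do not depend on the choice of tiling.

\section{Absolute Continuity of the Density of States Measure}\label{s.ac}

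The following assumptions are in force throughout the paper. Let $T\subset\R^d$, $d\ge1$, be a compact convex polytope of volume one. Let $f_1,\dots,f_m$ be similarities of $\R^d$, with ratios $e^{-\ell_j}<1$, such that the sets $f_j(T)$ have disjoint interiors and union $T$. Rotations and reflections are allowed. We assume that this scheme is \emph{incommensurable}:
$$
\ell_i/\ell_j\notin\Q\quad\text{for some } i,j.
$$
Write $\lmin$ and $\lmax$ for the smallest and largest $\ell_j$. For a word $w=w_1\dots w_n$ over $\{1,\dots,m\}$, put $f_w=f_{w_1}\circ\dots\circ f_{w_n}$ and $\ell(w)=\ell_{w_1}+\dots+\ell_{w_n}$, and let $w^-$ be $w$ without its last letter. The set of \emph{subdivision times}
$$
\Sk=\{\ell(w): w\text{ a word, possibly empty}\}
$$
is a locally finite semigroup. For $t\ge0$ let
$$
\Wk_t=\{w:\ \ell(w^-)\le t<\ell(w)\}.
$$
The tiles $e^tf_w(T)$, $w\in\Wk_t$, are similar to $T$ with ratios in $[e^{-\lmax},1)$, and they tile the closure of $D_t=e^t\intr T$.

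Fix real functions $v_1,\dots,v_m\in L^\infty(T)$ and put $\|v\|=\max_j\|v_j\|_\infty$. We exclude the trivial case in which they all equal the same constant. Define $U_t$ on $T$ and $V_t$ on $D_t$ by
$$
U_t(f_w(y))=v_{w_n}(y)\quad(w=w_1\dots w_n\in\Wk_t,\ y\in T),\qquad V_t(x)=U_t(e^{-t}x).
$$
Let $H_t=-\Delta+V_t$ on $D_t$, with Dirichlet boundary conditions. Two facts are immediate from the definitions.
\begin{enumerate}
\item[(F1)] If $\ell(u)\le t$, the restriction of $V_t$ to $e^tf_u(T)$ is an isometric copy of $V_{t-\ell(u)}$. In particular, for $t\ge M\ge\lmax$, the words in $\Wk_{t-M}$ decompose $V_t$ into copies of potentials $V_s$ with $M-\lmax\le s<M$.
\item[(F2)] The map $t\mapsto U_t$ is right-continuous and constant between consecutive points of $\Sk$. At $s\in\Sk$ it changes only on the cells $f_w(T)$ with $\ell(w)=s$.
\end{enumerate}

A potential $V$ on $\R^d$ is \emph{admissible} if its restriction to every cube is an isometric copy of a restriction of some $V_t$. Call a word $u$ \emph{interior} if $f_u(T)\subset\intr T$. Interior words exist, and for any of them the nested copies of $V_{n\ell(u)}$, $n\ge1$, given by (F1) define an admissible potential. We are interested in
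$$
H=-\Delta+V\quad\text{in }L^2(\R^d),\qquad V\text{ admissible}.
$$
By Proposition~\ref{p.dos} there is a measure $\nu$, the \emph{density of states measure}, such that for all $\phi\in C_c(\R)$,
\begin{equation}\label{e.dos}
\int\phi\,d\nu=\lim_{t\to\infty}e^{-dt}\Tr\phi(H_t)=\lim_{|Q|\to\infty}\frac1{|Q|}\Tr\phi(H_Q).
\end{equation}
Here $H_Q$ is the Dirichlet restriction of $H$ to a cube $Q$, and $\nu$ does not depend on the admissible potential.

\begin{theorem}\label{t.ac}
The measure $\nu$ is absolutely continuous. For every bounded open interval $I$ there is $C$ such that its density $\rho$ obeys
$$
\|\rho\|_{L^p(I)}\le Cp^d\quad\text{for all }1<p<\infty.
$$
\end{theorem}

\begin{remark}
By H\"older's inequality with $p=\log(1/|J|)$, short intervals $J\subset I$ satisfy $\nu(J)\le C|J|\log^d(1/|J|)$.
\end{remark}

We need two lemmas. The first one bounds the kinetic energy from below, and is stated in the generality required in Section~\ref{s.int}. Unmarked norms are $L^2$ norms.

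\begin{lemma}\label{l.kin}
For every $E_0>0$ there is $C$ with the following property. Suppose $t\ge\lmax$, $E\in[-E_0,E_0]$, $\mu\in\mathbb C$, $|\mu|\le2$, and $u\in H^1_0(D_t)$ is a weak solution of $(-\mu\Delta+V_t-E)u=g\in L^2$. Then
$$
\|u\|\le C(\|\nabla u\|+\|g\|).
$$
\end{lemma}

\begin{proof}
For each $s\ge0$, every letter $j$ is the last letter of a word in $\Wk_s$: precede it by $\lfloor s/\lmin\rfloor$ copies of a letter of length $\lmin$. So $U_s$ is not constant, and there is $\chi\in C_c^\infty(\intr T)$ with $\int\chi=0$ and $\int\chi U_s\ne0$. By (F2), only finitely many functions $U_s$ occur for $0\le s<\lmax$.

Decompose $D_t$ by (F1) with $M=\lmax$. Each cell $S$ then carries a test function $\chi\in C^\infty_c(\intr S)$ with $\int\chi=0$ and $\int\chi V_t=1$, whose $C^1$ norm is bounded independently of $S$ and $t$. If $u_S$ is the mean of $u$ over $S$, the equation gives
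$$
u_S=u_S\int\chi(V_t-E)=\int\chi(V_t-E)(u_S-u)+\int\chi g-\mu\int\nabla\chi\cdot\nabla u .
$$
The Poincar\'e inequality on $S$ now yields $\|u\|_{L^2(S)}\le C(\|\nabla u\|_{L^2(S)}+\|g\|_{L^2(S)})$. Square and sum over $S$.
\end{proof}

\begin{lemma}\label{l.ssf}
Let $I$ be a bounded interval and $D\subset\R^d$ a bounded open set. Consider two potentials on $D$, bounded by $\|v\|$, which agree outside a set of diameter at most $\operatorname{diam}T$. Let $\xi(E)$ be the difference of the eigenvalue counting functions of the corresponding Dirichlet Schr\"odinger operators. Then $\|\xi\|_{L^p(I)}\le Cp^d$ for all $p\ge1$, where $C$ depends only on $I$, $T$ and $\|v\|$.
\end{lemma}

\begin{proof}
By \cite[Theorems~1 and~2, and Remark~ii) after Theorem~1]{HKNSV}, there is $c>0$ such that
$$
\int_I\int_0^{|\xi(E)|}\big(e^{cy^{1/d}}-1\big)\,dy\,dE\le C,
$$
with constants that depend only on the stated data. Hence $\int_I\exp(c'|\xi|^{1/d})\le C$ for some $c'>0$. Now apply the inequality $y^{dp}\le(dp/c')^{dp}e^{c'y}$ with $y=|\xi|^{1/d}$.
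\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.ac}]
Let $\phi\in C_c(I)$ be non-negative, and put $\Phi(E)=\int_E^\infty\phi$. If $n_s(E)$ is the number of eigenvalues of $H_s$ not exceeding $E$, then $\Tr\Phi(H_s)=\int\phi\,n_s$.

Between consecutive subdivision times, $H_s$ is unitarily equivalent to the Dirichlet operator $-e^{-2s}\Delta+U$ on $\intr T$, with $U$ fixed. This is an analytic family with compact resolvent. Its eigenvalues $E_k(s)$ can be labelled analytically, and
$$
E_k'(s)=-2\|\nabla\psi_k\|^2,
$$
where $\psi_k$ is a corresponding normalized eigenfunction of $H_s$. By Lemma~\ref{l.kin}, there is $\kappa>0$ such that $E'_k(s)\le-\kappa$ whenever $E_k(s)\in I$ and $s\ge\lmax$. Therefore
\begin{equation}\label{e.flow}
\frac{d}{ds}\Tr\Phi(H_s)\ge\kappa\Tr\phi(H_s),\qquad s\ge\lmax,\ s\notin\Sk .
\end{equation}
Let $n_{s-}$ be the counting function on $D_s$ for the potential $U_{s-}(e^{-s}\,\cdot\,)$, that is, just before the subdivision. Integrating \eqref{e.flow} and accounting for the jumps, we get for $t\ge\lmax$
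\begin{equation}\label{e.weg}
\kappa\int_t^{t+1}\Tr\phi(H_s)\,ds\le\int\phi\,\Big(n_{t+1}+\sum_{s\in\Sk\cap(t,t+1]}|n_s-n_{s-}|\Big).
\end{equation}

By (F2), the tiles subdivided during $(t,t+1]$ correspond to the words with $t<\ell(w)\le t+1$. The cells $f_w(T)$ of these words have volume at least $e^{-d(t+1)}$, and almost every point of $T$ lies in at most $1+1/\lmin$ of them. Hence
\begin{equation}\label{e.count}
\#\{w:\ t<\ell(w)\le t+1\}\le Ce^{dt}.
\end{equation}
At the moment of its subdivision, a tile is congruent to $T$. Changing the potential one tile at a time and applying Lemma~\ref{l.ssf}, we find that the sum in \eqref{e.weg} has $L^p(I)$ norm at most $Cp^de^{dt}$. Also $n_{t+1}\le Ce^{dt}$ on $I$, by comparison with the Dirichlet Laplacian. Divide \eqref{e.weg} by $e^{dt}$ and let $t\to\infty$. By \eqref{e.dos},
$$
\int\phi\,d\nu\le Cp^d\|\phi\|_{L^{p'}(I)},\qquad \frac1p+\frac1{p'}=1.
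$$
The theorem follows by duality.
\end{proof}

For tight-binding operators the same argument gives a bounded density. Fix $\beta>0$ and $x_0\in\intr T$, and mark the point $x_w=e^tf_w(x_0)$ in each tile. Let $h_t$ be the matrix indexed by $\Wk_t$ whose $(w,w')$ entry is $|x_w-x_{w'}|^{-\beta}$ if the two tiles are distinct and touch, and zero otherwise.

\begin{theorem}\label{t.tb}
There is a measure $\nu'$ such that $e^{-dt}\Tr\phi(h_t)\to\int\phi\,d\nu'$ for all $\phi\in C_c(\R)$. On $\R\setminus\{0\}$ it is absolutely continuous, with density at most $C/|E|$.
\end{theorem}

\begin{proof}
Each tile touches boundedly many others, and the matrices $h_t$ are uniformly bounded. We use the interlacing bound
\begin{equation}\label{e.rank}
|\Tr\Phi(A)-\Tr\Phi(B)|\le\rank(A-B)\,\|\Phi'\|_{L^1}.
\end{equation}
For $t\ge\lmax$, the matrix $h_t$ differs from $\bigoplus_jh_{t-\ell_j}$ by a matrix of rank $O(e^{(d-1)t})$. So for $\phi\in C^1_c(\R)$, Lemma~\ref{l.ren} applies to $Z(t)=e^{-dt}\Tr\phi(h_t)$, and $\nu'$ exists.

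Let $\phi\in C_c((0,\infty))$ be non-negative, and put $\Phi(E)=\int_{-\infty}^E\phi(y)\,dy/y$. Between subdivision times $h_s$ is $e^{-\beta s}$ times a fixed matrix, so
$$
\frac d{ds}\Tr\Phi(h_s)=-\beta\Tr\phi(h_s).
$$
Adding zero rows and columns does not change $\Tr\Phi$. After doing so, each subdivided tile contributes a perturbation of bounded rank. By \eqref{e.count} and \eqref{e.rank},
$$
\beta\int_t^{t+1}\Tr\phi(h_s)\,ds\le Ce^{dt}\int\phi(y)\,\frac{dy}{y}.
$$
Divide by $e^{dt}$ and let $t\to\infty$. For negative energies, replace $h_t$ by $-h_t$.
\end{proof}

\section{Intervals in the Spectrum}\label{s.int}

By Proposition~\ref{p.spec}, all admissible potentials give the same spectrum, which we denote by $\Sigma$. Let $a=(a_1,\dots,a_k)$ list the distinct numbers among $\ell_1,\dots,\ell_m$, so that $\Sk=\{n\cdot a: n\in\Z^k,\ n_i\ge0\}$. In this section we impose two more conditions.
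\begin{enumerate}
\item[(D)] For every $\eps>0$ there is $c_\eps>0$ such that $|n\cdot a|\ge c_\eps e^{-\eps|n|}$ for all $n\in\Z^k\setminus\{0\}$.
\item[(G)] There are two interior words $u',u''$ such that no letter of $u'$ has the same contraction ratio as a letter of $u''$.
\end{enumerate}

\begin{theorem}\label{t.int}
Suppose that {\rm (D)} and {\rm (G)} hold.

{\rm (a)} The set $\Sigma$ is the closure of its interior.

{\rm (b)} For every $\eps>0$ there is $\gamma>0$, depending only on $\eps$ and the scheme, such that
$$
\big[\max\{\eps,\|v\|/\gamma\},\infty\big)\subset\Sigma .
$$
\end{theorem}

\begin{remark}
Part {\rm (b)} gives a half-line at every coupling. It also shows that $[\eps,\infty)\subset\Sigma\subset[-\|v\|,\infty)$ once $\|v\|$ is small enough.
\end{remark}

\begin{remark}
Condition {\rm (D)} holds for almost every $a$. By Baker's theorem \cite[Theorem~3.1]{Ba}, it also holds whenever the numbers $e^{-a_i}$ are algebraic and multiplicatively independent.
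\end{remark}

We begin with the arithmetic step. Call a time $t$ \emph{safe} if $\dist(t,\Sk)\ge e^{-t/4}$. Since $\#(\Sk\cap[0,t])=O(t^k)$,
\begin{equation}\label{e.safe}
|\{s\in[t,t+1]:\ s\text{ is not safe}\}|\to0\quad\text{as }t\to\infty .
\end{equation}

\begin{lemma}\label{l.choice}
If $t$ is safe and sufficiently large, then $\dist(t+\ell(u),\Sk)\ge e^{-t/4}$ for at least one $u\in\{u',u''\}$.
\end{lemma}

\begin{proof}
Write $\ell(u')=p'\cdot a$ and $\ell(u'')=p''\cdot a$, where $p',p''$ count the letters of each ratio. By (G), these vectors have disjoint supports. If the claim fails, there are $n',n''\in\Z^k$ with non-negative entries of size $O(t)$ such that
$$
|t-(n'-p')\cdot a|<e^{-t/4},\qquad |t-(n''-p'')\cdot a|<e^{-t/4}.
$$
For large $t$, condition (D) forces $n'-p'=n''-p''$. In each coordinate, one of $p'$ and $p''$ vanishes. So this common vector has non-negative entries, and $t$ is not safe, a contradiction.
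\end{proof}

The next two lemmas concern a real potential $q$ on a bounded open set $D\subset\R^d$. A \emph{quasimode with error $\eps$} for an operator $A$ on $D$ is a function $\psi\in H^2(\R^d)$, compactly supported in $D$, with $\|\psi\|=1$ and $\|A\psi\|\le\eps$. We call $q$ \emph{$K$-coercive} if $|q|\le K$ and
$$
\|u\|\le K(\|\nabla u\|+\|g\|)
$$
whenever $u\in H^1_0(D)$ solves $(-\mu\Delta+q)u=g\in L^2$ with $\mu\in\mathbb C$, $|\mu|\le2$.

The first lemma turns a quasimode into an exact solution by a small change of the kinetic term.

\begin{lemma}\label{l.tune}
For every $K$ there are $\eps_0,c,A>0$, depending only on $K$ and $d$, with the following property. Let $q$ be $K$-coercive, and let $\psi$ be a quasimode for $-\Delta+q$ with error $\eps\in(0,\eps_0]$. Then there are $\mu\in\R$ and $0\ne\varphi\in H^1_0(D)$ such that
$$
|\mu-1|\le A\eps\le\tfrac12,\qquad(-\mu\Delta+q)\varphi=0,\qquad|\langle\psi,\varphi\rangle|^2\ge c|D|^{-1}\|\varphi\|^2 .
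$$
\end{lemma}

\begin{proof}
Equip $H^1_0(D)$ with the norm $\|\nabla\varphi\|$. The form $-\int q|\varphi|^2$ defines a compact self-adjoint operator on this space. So there are an orthonormal basis $(\varphi_n)$ and real numbers $\mu_n$ with $(-\mu_n\Delta+q)\varphi_n=0$. Put $b_n=\langle\psi,\varphi_n\rangle$, the inner product being that of $L^2$. For $0<\eta\le1$, the function
$$
u=\sum_n\frac{b_n}{1+i\eta-\mu_n}\,\varphi_n
$$
solves $(-(1+i\eta)\Delta+q)u=\psi$, and
$$
G(\eta):=\|\nabla u\|^2=\sum_n\frac{|b_n|^2}{(\mu_n-1)^2+\eta^2}.
$$
By coercivity, $\|u\|\le K(G(\eta)^{1/2}+1)$.

Pair the equation with $u$ and take imaginary parts. This gives $\eta G(\eta)\le\|u\|$, and hence $G(1)\le C_1$. Pairing it with $\psi$ instead gives
$$
1=\langle u,(-\Delta+q)\psi\rangle+i\eta\langle\nabla u,\nabla\psi\rangle .
$$
Take $\eta=\eps$ and note that $\|\nabla\psi\|^2\le K+\eps$. We obtain $G(\eps)\ge c_1\eps^{-2}$ if $\eps_0$ is small. The constants $C_1,c_1>0$ depend only on $K$.

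Put $A=(4C_1/c_1)^{1/2}$, and decrease $\eps_0$ so that $A\eps_0\le1/2$. The terms with $|\mu_n-1|>A\eps$ contribute at most $2(A\eps)^{-2}G(1)\le\frac12c_1\eps^{-2}$ to $G(\eps)$. Therefore
$$
\sum_{|\mu_n-1|\le A\eps}|b_n|^2\ge c_1/2 .
$$
On the span of the $\varphi_n$ in this sum we have $\|\nabla\varphi\|^2\le2K\|\varphi\|^2$. Their number is thus at most the number of Dirichlet eigenvalues of $-\Delta$ on $D$ not exceeding $2K$, which is at most $C|D|$. One of them has $|b_n|^2\ge c_1/(2C|D|)$, and $\|\varphi_n\|\le K$ by coercivity.
\end{proof}

The second lemma is a finite-volume version of Shnol's argument. It turns an exact solution back into a quasimode, with a much smaller error.

\begin{lemma}\label{l.cut}
For every $K$ there is $R_0=R_0(K,d)$ with the following property. Let $|q|\le K$ and $\mu\in[\frac12,2]$, and let $0\ne\varphi\in H^1_0(D)$ solve $(-\mu\Delta+q)\varphi=0$. Suppose that $B\subset D$ is compact and
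$$
\dist(B,\partial D)\ge R\ge R_0,\qquad\|\varphi\|^2_{L^2(B)}\ge R^{-d-1}\|\varphi\|^2 .
$$
Then $-\mu\Delta+q$ has a quasimode with error $R^{-2/3}$.
\end{lemma}

\begin{proof}
Put $L=R^{3/4}$. For $1\le j\le R^{1/4}-1$, let $B_j$ be the $jL$-neighborhood of $B$, and let $m_j=\|\varphi\|^2_{L^2(B_j)}$. These numbers increase, and they lie between $R^{-d-1}\|\varphi\|^2$ and $\|\varphi\|^2$. So for large $R$ there is $j$ with $m_{j+3}\le2m_j$.

Choose a smooth $\chi$ equal to $1$ on $B_{j}$ and supported in $B_{j+2}$, with $|\nabla\chi|+|\Delta\chi|\le C/L$. By Caccioppoli's inequality, $\|\nabla\varphi\|^2_{L^2(B_{j+2})}\le Cm_{j+3}$. Hence
$$
\|(-\mu\Delta+q)\chi\varphi\|=\mu\|2\nabla\chi\cdot\nabla\varphi+\varphi\Delta\chi\|\le CL^{-1}m_j^{1/2}\le CR^{-3/4}\|\chi\varphi\| .
$$
Normalizing $\chi\varphi$ gives the quasimode.
\end{proof}

To obtain estimates that are uniform at high energy, we allow a change of the unit of length. Given $E\in\R$ and $\omega>0$, put
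$$
q_t(x)=\omega^{-2}\big(V_t(x/\omega)-E\big),\qquad x\in\omega D_t .
$$
Then $-\Delta+q_t$ is unitarily equivalent to $\omega^{-2}(H_t-E)$. Say that $E$ is \emph{reached at time $t$} if $t$ is safe and $-\Delta+q_t$ has a quasimode with error $e^{-t/2}$. The following proposition shows that this condition, which involves a single patch, places $E$ in the spectrum.

\begin{prop}\label{p.main}
Suppose that {\rm (D)} and {\rm (G)} hold. For every $K$ there is $t_0$, depending only on $K$ and the scheme, with the following property. Assume that $\omega\ge1/K$ and that $q_t$ is $K$-coercive for all $t\ge\lmax$. If $E$ is reached at some time $t\ge t_0$, then $E\in\Sigma$.
\end{prop}

\begin{proof}
We show that $E$ is also reached at a time $t'\ge t+\lmin/2$. Iterating then gives quasimodes with arbitrarily small errors, so $E\in\Sigma$ by Proposition~\ref{p.spec}. All constants below depend only on $K$ and the scheme, and $t_0$ is taken large in terms of them.

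Choose $u\in\{u',u''\}$ by Lemma~\ref{l.choice}, and put $\tau=t+\ell(u)$ and $D=\omega D_\tau$. By (F1), the given quasimode has a copy $\psi$ in $\omega e^\tau f_u(T)$, which is a quasimode for $-\Delta+q_\tau$ with error $e^{-t/2}$. Since $u$ is interior, its support $B$ satisfies
$$
\dist(B,\partial D)\ge R:=c_0\,\omega e^t
$$
for a constant $c_0>0$. Note that $|D|\le CR^d$ and $R\ge c_0e^t/K$.

Lemma~\ref{l.tune} gives a number $\mu=e^{-2s}$ with $|s|\le Ce^{-t/2}$, and a nonzero solution $\varphi\in H_0^1(D)$ of $(-\mu\Delta+q_\tau)\varphi=0$ with
$$
\|\varphi\|^2_{L^2(B)}\ge|\langle\psi,\varphi\rangle|^2\ge c|D|^{-1}\|\varphi\|^2\ge R^{-d-1}\|\varphi\|^2 .
$$
By Lemma~\ref{l.cut}, the operator $-e^{-2s}\Delta+q_\tau$ has a quasimode with error $R^{-2/3}\le Ce^{-2t/3}$.

Put $t'=\tau+s$, so that $t+\lmin/2\le t'\le t+C$. We have $|s|<e^{-t/4}\le\dist(\tau,\Sk)$. Thus there is no subdivision time between $\tau$ and $t'$, and (F2) gives $q_{t'}(x)=q_\tau(e^{-s}x)$. The unitary dilation by $e^s$ therefore carries $-e^{-2s}\Delta+q_\tau$ to $-\Delta+q_{t'}$. So the latter operator has a quasimode with error $Ce^{-2t/3}\le e^{-t'/2}$. Finally,
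$$
\dist(t',\Sk)\ge e^{-t/4}-Ce^{-t/2}\ge e^{-\lmin/8}e^{-t/4}\ge e^{-t'/4},
$$
so $t'$ is safe.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.int}]
We start with (b). Let $E\ge\eps$ and $\|v\|\le\gamma E$, where $\gamma\le1/2$ will be chosen below. Take $\omega=\sqrt E$. Then $|q_t+1|\le\gamma$. If $u\in H^1_0$ solves $(-\mu\Delta+q_t)u=g$ with $|\mu|\le2$, pairing with $u$ gives
$$
\tfrac12\|u\|^2\le2\|\nabla u\|^2+\|g\|\,\|u\|,
$$
so $\|u\|\le2(\|\nabla u\|+\|g\|)$. Thus Proposition~\ref{p.main} applies with $K=\max\{2,\eps^{-1/2}\}$, and $t_0$ depends on neither $E$ nor $v$.

Fix $0\ne\chi\in C^\infty_c(\intr T)$. After normalization, the function $\chi(x/(\omega e^t))e^{ix_1}$ is a quasimode for $-\Delta+q_t$ with error $\gamma+C_\eps e^{-t}$. By \eqref{e.safe}, we can choose a safe $t\ge t_0$ with $C_\eps e^{-t}\le\frac12e^{-t/2}$. Put $\gamma=\frac12e^{-t/2}$. Then $E$ is reached at time $t$, so $E\in\Sigma$.

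For (a), let $E_0\in\Sigma$ and $0<\delta<1$, and take $\omega=1$. By Lemma~\ref{l.kin}, there is $K\ge1$ such that $V_t-E$ is $K$-coercive for all $t\ge\lmax$ and $|E-E_0|\le3$. By Proposition~\ref{p.spec}, there is an interval $J$ of positive length such that $H_s-E_0$ has a quasimode with error $\delta$ for every $s\in J$. Let $u$ be an interior word. By \eqref{e.safe}, there are arbitrarily large safe times of the form $t=s+n\ell(u)$ with $s\in J$ and $n\ge1$.

For such $t$, fact (F1) gives a quasimode $\psi$ for $H_t-E_0$, with error $\delta$, that is supported in $e^tf_{u^n}(T)\subset e^tf_u(T)$. Its support is at distance at least $R=c_0e^t$ from $\partial D_t$. The spectral measure of $\psi$ for $H_t$ gives mass at least $3/4$ to $[E_0-2\delta,E_0+2\delta]$, and this interval contains at most $C|D_t|$ eigenvalues. So one of them, say $E_1$, has a normalized eigenfunction $\varphi$ with $|\langle\psi,\varphi\rangle|^2\ge c|D_t|^{-1}$.

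If $t$ is large, Lemma~\ref{l.cut} gives a quasimode for $H_t-E_1$ with error $R^{-2/3}\le\frac12e^{-t/2}$. Consequently every $E$ with $|E-E_1|\le\frac12e^{-t/2}$ is reached at time $t$, and belongs to $\Sigma$ by Proposition~\ref{p.main}. Thus $E_1$ is an interior point of $\Sigma$ within $2\delta$ of $E_0$.
\end{proof}

\section{Generalized Pinwheel Hamiltonians and Other Examples}\label{s.ex}

Let $T$ be a right triangle with an acute angle $\theta$. The altitude to the hypotenuse cuts $T$ into two similar triangles, with ratios $\sin\theta$ and $\cos\theta$. Cutting the second one into four congruent triangles similar to $T$ gives Sadun's \emph{five-triangle scheme} \cite{Sa}, with ratios $\sin\theta$ and $\frac12\cos\theta$. For $\tan\theta=\frac12$ it produces the pinwheel tiling \cite{Ra}. Cutting both triangles along their midlines instead gives an \emph{eight-triangle scheme}, with ratios $\frac12\sin\theta$ and $\frac12\cos\theta$. Finally, in the \emph{cube scheme}, whose planar version appears in \cite{SS}, the cube $[0,1]^d$ is cut into a central cube of side $3/5$ and $5^d-3^d$ cubes of side $1/5$.

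In each case the functions $v_j$ are arbitrary. The analogue of the Fibonacci potential is the two-valued choice in which $v_j=\lambda$ for the maps with one ratio, and $v_j=0$ for those with the other.

\begin{theorem}\label{t.ex}
{\rm (a)} For all but countably many $\theta$, the density of states measure of the five-triangle scheme is absolutely continuous for all bounded $v_1,\dots,v_5$.

{\rm (b)} For almost every $\theta$, and all bounded $v_1,\dots,v_8$, the eight-triangle scheme has an absolutely continuous density of states measure, and its spectrum is the closure of its interior and contains a half-line.

{\rm (c)} The conclusions of {\rm (b)} hold for the cube scheme in every dimension.
\end{theorem}

\begin{remark}
Incommensurability cannot be dropped. Cutting an interval in the ratio $r:(1-r)$ gives an incommensurable scheme for all but countably many $r$, and Theorem~\ref{t.ac} applies. For $r=\frac{\sqrt5-1}2$ one has $1-r=r^2$ and obtains the Fibonacci tiling. The corresponding operators have zero-measure spectrum under a mild non-degeneracy assumption \cite{DFG14}.
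\end{remark}

\begin{proof}[Proof of Theorem~\ref{t.ex}]
For a constant potential the conclusions are classical, so we may keep our standing assumptions. In both triangle schemes, $a_1/a_2$ is a non-constant analytic function of $\theta$. It is therefore irrational for all but countably many $\theta$, and (D) holds for almost every $\theta$. Part (a) follows from Theorem~\ref{t.ac}.

For (b) it remains to check (G). Let $f$ be the map of the scheme that sends $T$ onto the middle triangle $M$ of one of the two halves. The set $M\cap\partial T$ consists of two vertices of $M$, and neither is a vertex of $T$. Since $f^{-1}$ sends vertices of $M$ to vertices of $T$, the fixed point of $f$ lies in $\intr T$. So a power of this letter is an interior word. The two halves provide the two words required by (G).

For (c), the ratios $3/5$ and $1/5$ are rational and multiplicatively independent, so (D) holds. The central cube gives an interior word of one letter. The cube $[4/25,1/5]^d$ gives an interior word of two letters, both with ratio $1/5$. Now apply Theorems~\ref{t.ac} and~\ref{t.int}.
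\end{proof}

\section{Questions and Open Problems}\label{s.q}

\begin{enumerate}
\item Is the density of states measure absolutely continuous at weak coupling for the Penrose tiling or the Conway--Radin pinwheel tiling? For commensurable schemes, the limit in \eqref{e.dos} exists in general only along arithmetic progressions of times, and \eqref{e.weg} controls only an average over a family of different operators.

\item Does Theorem~\ref{t.int} hold for the five-triangle scheme? Condition (G) fails there, because the only map with ratio $\sin\theta$ fixes a vertex of $T$. Can (D) be replaced by incommensurability?

\item Is the density $\rho$ locally bounded, as it is away from zero in Theorem~\ref{t.tb}? The loss in Theorem~\ref{t.ac} comes entirely from Lemma~\ref{l.ssf}.

\item What is the spectral type of $H$? Our results say nothing about it. In particular, is there absolutely continuous spectrum at high energies when $d\ge2$?
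\end{enumerate}

\appendix

\section{The Density of States Measure and the Spectrum}

Put $p_j=e^{-d\ell_j}$, so that $\sum_jp_j=1$.

\begin{lemma}\label{l.ren}
Let $Z:[0,\infty)\to\R$ be bounded and continuous off $\Sk$, and suppose that $Z(t)=\sum_jp_jZ(t-\ell_j)+O(e^{-t})$ for $t\ge\lmax$. Then $Z(t)$ converges as $t\to\infty$.
\end{lemma}

\begin{proof}
Extend $Z$ by zero to negative times. The function $Z(t)-\sum_jp_jZ(t-\ell_j)$ is $O(e^{-t})$ and continuous off a locally finite set, so it is directly Riemann integrable. By incommensurability, the distribution $\sum_jp_j\delta_{\ell_j}$ is non-arithmetic. The claim is now the key renewal theorem \cite[Section~XI.1]{Fe}.
\end{proof}

\begin{prop}\label{p.dos}
There is a locally finite measure $\nu$ such that \eqref{e.dos} holds for every admissible potential.
\end{prop}

\begin{proof}
Fix $\tau>0$. Let $D$ be a bounded open set carrying a potential bounded by $\|v\|$, and let $S_1,\dots,S_n\subset D$ be disjoint open convex sets. Then the Dirichlet operators satisfy
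\begin{equation}\label{e.add}
0\le\Tr e^{-\tau H_D}-\sum_i\Tr e^{-\tau H_{S_i}}\le C_\tau\Big(\big|D\setminus\textstyle\bigcup_iS_i\big|+\sum_i|\partial S_i|\Big),
\end{equation}
where $|\partial S_i|$ is surface area. Indeed, by the Feynman--Kac formula, the heat kernels are bounded by $C_\tau$ on the diagonal. At $x\in S_i$, the two diagonal values differ by at most $C_\tau$ times the probability that a Brownian bridge at $x$ leaves $S_i$. This probability is at most $C\exp(-c\dist(x,\partial S_i)^2/\tau)$, whose integral over the convex set $S_i$ is $O(|\partial S_i|)$.

Apply \eqref{e.add} to $D_t$ and its $m$ cells $e^tf_j(\intr T)$. By (F1), the function $Z(t)=e^{-dt}\Tr e^{-\tau H_t}$ satisfies the hypotheses of Lemma~\ref{l.ren}, and so has a limit $Z_\infty$.

Next let $Q$ be a large cube, on which $V$ is a copy of a restriction of some $V_t$. Decompose $V_t$ by (F1) with a fixed large $M$. The cells contained in $Q$ cover all of $Q$ except for a volume $O(e^M|\partial Q|)$, and their total surface area is $O(e^{-M}|Q|)$. By \eqref{e.add},
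$$
\limsup_{|Q|\to\infty}\Big|\frac1{|Q|}\Tr e^{-\tau H_Q}-Z_\infty\Big|\le Ce^{-M}+\sup_{s\ge M-\lmax}|Z(s)-Z_\infty| .
$$
The right-hand side tends to zero as $M\to\infty$. Since $\tau>0$ is arbitrary, the continuity theorem for Laplace transforms \cite[Section~XIII.1]{Fe} gives \eqref{e.dos}.
\end{proof}

\begin{prop}\label{p.spec}
For an admissible potential and $E\in\R$, the following are equivalent.
\begin{enumerate}
\item[(i)] $E$ belongs to the spectrum of $H$.
\item[(ii)] For every $\delta>0$ there is $t$ such that $H_t-E$ has a quasimode with error $\delta$.
\item[(iii)] For every $\delta>0$ there is an interval $J$ of positive length such that $H_t-E$ has a quasimode with error $\delta$ for all $t\in J$.
\end{enumerate}
In particular, the spectrum is the same for all admissible potentials.
\end{prop}

\begin{proof}
Statement (i) implies (ii) by Weyl's criterion, since $C_c^\infty(\R^d)$ is a core for $H$ and $V$ is admissible.

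Suppose that $\psi$ is a quasimode for $H_t-E$ with error $\delta/2$. For small $s\ge0$ we have $U_{t+s}=U_t$ by (F2). The dilate of $\psi$ by $e^s$ is then a quasimode for $H_{t+s}-E$ with error $\delta/2+2s\|\Delta\psi\|$. So (ii) implies (iii).

Finally, assume (iii). By (F1), an admissible potential contains copies of $V_{t'}$ for arbitrarily large $t'$. By incommensurability, every interval of length $|J|$ that lies far enough to the right meets $\Sk$. So for large $t'$ there is a word $u$ with $t'-\ell(u)\in J$, and $V$ contains a copy of $V_t$ for some $t\in J$. Hence $E$ is within $\delta$ of the spectrum of $H$, and (i) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARW} A.~Algom, F.~Rodriguez Hertz, Z.~Wang, Absolutely continuous convolutions and projections of fractal measures, arXiv:2609.36035.

\bibitem{Ba} A.~Baker, \emph{Transcendental Number Theory}, Cambridge University Press, 1975.

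\bibitem{BK} J.~Bourgain, A.~Klein, Bounds on the density of states for Schr\"odinger operators, \emph{Invent. Math.} 194 (2013), 41--72.

\bibitem{CS} W.~Craig, B.~Simon, Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices, \emph{Comm. Math. Phys.} 90 (1983), 207--218.

\bibitem{DEFM} D.~Damanik, M.~Embree, J.~Fillman, M.~Mei, Discontinuities of the integrated density of states for Laplacians associated with Penrose and Ammann--Beenker tilings, arXiv:2209.01443.

\bibitem{DFG14} D.~Damanik, J.~Fillman, A.~Gorodetski, Continuum Schr\"odinger operators associated with aperiodic subshifts, \emph{Ann. Henri Poincar\'e} 15 (2014), 1123--1144.

\bibitem{DFG21} D.~Damanik, J.~Fillman, A.~Gorodetski, Multidimensional Schr\"odinger operators whose spectrum features a half-line and a Cantor set, \emph{J. Funct. Anal.} 280 (2021), 108911.

\bibitem{DG} D.~Damanik, A.~Gorodetski, Spectral and quantum dynamical properties of the weakly coupled Fibonacci Hamiltonian, \emph{Comm. Math. Phys.} 305 (2011), 221--277.

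\bibitem{DGS} D.~Damanik, A.~Gorodetski, B.~Solomyak, Absolutely continuous convolutions of singular measures and an application to the square Fibonacci Hamiltonian, \emph{Duke Math. J.} 164 (2015), 1603--1640.

\bibitem{Fe} W.~Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, 2nd ed., Wiley, 1971.

\bibitem{FS} N.~P.~Frank, L.~Sadun, Fusion tilings with infinite local complexity, arXiv:1201.3911.

\bibitem{HKNSV} D.~Hundertmark, R.~Killip, S.~Nakamura, P.~Stollmann, I.~Veseli\'c, Bounds on the spectral shift function and the density of states, \emph{Comm. Math. Phys.} 262 (2006), 489--503; arXiv:math-ph/0412078.

\bibitem{JK} S.~Jitomirskaya, I.~Kachkovskiy, All couplings localization for quasiperiodic operators with monotone potentials, \emph{J. Eur. Math. Soc.} 21 (2019), 777--795.

\bibitem{KPS} Yu.~Karpeshina, L.~Parnovski, R.~Shterenberg, Bethe--Sommerfeld conjecture and absolutely continuous spectrum of multi-dimensional quasi-periodic Schr\"odinger operators, arXiv:2010.05881.

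\bibitem{KLS} S.~Klassert, D.~Lenz, P.~Stollmann, Discontinuities of the integrated density of states for random operators on Delone sets, \emph{Comm. Math. Phys.} 241 (2003), 235--243.

\bibitem{LPPV} D.~Lenz, N.~Peyerimhoff, O.~Post, I.~Veseli\'c, Continuity of the integrated density of states on random length metric graphs, arXiv:0811.4513.

\bibitem{Pa} L.~Parnovski, Bethe--Sommerfeld conjecture, \emph{Ann. Henri Poincar\'e} 9 (2008), 457--508.

\bibitem{Ra} C.~Radin, The pinwheel tilings of the plane, \emph{Ann. of Math.} 139 (1994), 661--702.

\bibitem{Sa} L.~Sadun, Some generalizations of the pinwheel tiling, \emph{Discrete Comput. Geom.} 20 (1998), 79--110.

\bibitem{SS} Y.~Smilansky, Y.~Solomon, Multiscale substitution tilings, \emph{Proc. London Math. Soc.} 123 (2021), 517--564.

\bibitem{Su} A.~S\"ut\H{o}, Singular continuous spectrum on a Cantor set of zero Lebesgue measure for the Fibonacci Hamiltonian, \emph{J. Statist. Phys.} 56 (1989), 525--531.

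\bibitem{We} F.~Wegner, Bounds on the density of states in disordered systems, \emph{Z. Phys. B} 44 (1981), 9--15.

\end{thebibliography}

\end{document}
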